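\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm_intro}{Theorem}
\newtheorem{cor_intro}[thm_intro]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem_intro}[thm_intro]{Remark}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\hb}{\mathrm{H}_{\mathrm b}}
\newcommand{\cb}{\mathrm{C}_{\mathrm b}}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\acts}{\curvearrowright}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\res}{\operatorname{res}}

\title[Bounded cohomology from hyperbolic actions]{Actions on trees and hyperbolic spaces yielding bounded cohomology in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

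\begin{abstract}
We extend to all degrees the trichotomy of Iozzi, Pagliantini and Sisto for actions on trees: the bounded cohomology of such an action either vanishes in positive degrees or contains that of a free group as a direct summand. The second alternative holds for every action on a hyperbolic space with two independent inequivalent loxodromic elements, with no properness or separation assumption, and the splitting can be made almost isometric. For a countable group with such an action, the bounded cohomology is isomorphic in every degree to that of the free group of rank two. We give applications to lattices in products of trees, Burger--Mozes groups and homeomorphism groups of surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Brooks \cite{Brooks}, the main source of bounded cohomology in degree two has been to count the translates of a fixed segment along the geodesics of a negatively curved space. It is well understood when this succeeds. Iozzi, Pagliantini and Sisto \cite{IPS} proved that a minimal action on a tree with all valences at least three yields infinitely many independent classes, unless it fixes an end or is highly transitive on geodesics. For hyperbolic spaces, Bestvina and Fujiwara \cite{BF} showed that two independent inequivalent loxodromic elements suffice. In higher degrees, Monod and Zhou \cite[Theorem~B]{MZ} have recently proved that $\hb^n(F)$ is infinite dimensional for every non-abelian free group $F$ and every $n\geq2$.

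\medskip
In this paper we show that the hypotheses of \cite{IPS} and \cite{BF} are enough to carry all the bounded cohomology of a free group to the acting group.

\medskip
To state the results, let $\Gamma$ act on a set $X$ with basepoint $o$. We write $\hb^\bullet(\Gamma\acts X)$ for the cohomology of the complex $\cb^n(\Gamma\acts X):=\ell^\infty(X^{n+1})^\Gamma$ with the homogeneous differential. For $X=\Gamma$ this is the real bounded cohomology $\hb^\bullet(\Gamma)$. For a subgroup $F<\Gamma$, the orbit map of $o$ induces
\[
\res\colon \cb^\bullet(\Gamma\acts X)\longrightarrow\cb^\bullet(\Gamma)\longrightarrow\cb^\bullet(F).
\]
An \emph{extension operator} is a linear cochain map $E\colon\cb^\bullet(F)\to\cb^\bullet(\Gamma\acts X)$, bounded in each degree, with $\res\circ E=\mathrm{id}$. If one exists, then $\hb^n(F)$ is a direct summand of the seminormed spaces $\hb^n(\Gamma\acts X)$ and $\hb^n(\Gamma)$ for every $n$.

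In Section~\ref{sec:trees} we prove:

\begin{thm_intro}\label{thm:trees}
Let $\Gamma$ act minimally on a simplicial tree $\TT$ with vertex set $\VV$ and all valences at least $3$. Then exactly one of the following holds.
\begin{enumerate}[$(i)$]
\item The action is locally $\infty$-transitive: the stabiliser of each vertex is transitive on each sphere centred at that vertex.
\item $\Gamma$ fixes a point of $\partial\TT$.
\item There are a free subgroup $F<\Gamma$ of countably infinite rank and an extension operator $\cb^\bullet(F)\to\cb^\bullet(\Gamma\acts\VV)$.
\end{enumerate}
In cases $(i)$ and $(ii)$, $\hb^n(\Gamma\acts\VV)=0$ for all $n\geq1$. In case $(iii)$, $\hb^n(\Gamma\acts\VV)$ and $\hb^n(\Gamma)$ are infinite dimensional for all $n\geq2$.
\end{thm_intro}

Conditions $(i)$ and $(ii)$ are equivalent to those of \cite[Theorem~1]{IPS}, whose third alternative concerns degree two only. The vanishing in case $(i)$ is essentially due to Bucher and Monod \cite{BuMo}. The new part is $(iii)$, and it does not depend on the space being a tree.

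Following \cite{BF}, two loxodromic elements $g,g'$ of a group $\Gamma$ acting on a hyperbolic space are \emph{equivalent}, written $g\sim g'$, if there is a constant $C$ such that, for arbitrarily large $i,j>0$, some $\gamma\in\Gamma$ satisfies
\[
d(\gamma o,o)\leq C\qquad\text{and}\qquad d(\gamma g^io,g'^jo)\leq C.
\]
That is, $\Gamma$ moves arbitrarily long pieces of one oriented quasi-axis uniformly close to the other. They are \emph{independent} if they have no common fixed point at infinity. Our main result, proved in Section~\ref{sec:main}, is the following.

\begin{thm_intro}\label{thm:main}
Let $\Gamma$ act by isometries on a geodesic hyperbolic space $X$, with two independent loxodromic elements that are not equivalent. For all $\varepsilon>0$ and $n_0\in\NN$ there are a free subgroup $F<\Gamma$ of countably infinite rank and an extension operator $E\colon\cb^\bullet(F)\to\cb^\bullet(\Gamma\acts X)$ whose norm is at most $1+\varepsilon$ in all degrees $n\leq n_0$.

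In particular, $\hb^n(\Gamma)$ is infinite dimensional for every $n\geq2$.
\end{thm_intro}

\begin{rem_intro}\label{rem:sharp}
For an action with two independent loxodromic elements, the hypothesis of Theorem~\ref{thm:main} holds exactly when there is a non-zero homogeneous quasimorphism $\varphi$ with $|\varphi(g)|\leq C\,d(o,go)+C$ for some $C$. One direction is the construction of \cite{BF}. Conversely, if $\varphi(g)\neq0$ then $g$ is loxodromic. If $g\sim g^{-1}$, then $\gamma$ and $g^j\gamma g^i$ would both move $o$ a bounded distance, so $(i+j)\varphi(g)$ would be bounded. Hence $g\not\sim g^{-1}$, and a suitable conjugate of $g^{-1}$ is independent of $g$.

The norm of an extension operator is at least $1$. We do not know whether $\varepsilon=0$ can be achieved.
\end{rem_intro}

For countable groups we can replace ``direct summand'' by ``isomorphic''. An isomorphism of seminormed spaces is a bounded linear bijection with bounded inverse.

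\begin{thm_intro}\label{thm:iso}
If $\Gamma$ is countable and admits an action as in Theorem~\ref{thm:main}, then $\hb^n(\Gamma)\cong\hb^n(F_2)$ as seminormed spaces for every $n\geq2$.
\end{thm_intro}

By \cite[Proposition~6]{BF} and \cite{Osin}, this includes all countable acylindrically hyperbolic groups. We prove it in Section~\ref{sec:iso}, together with the following complement to \cite[Corollary~3]{IPS}.

\begin{cor_intro}\label{cor:lattices}
Let $\TT_1,\TT_2$ be locally finite regular trees of valence at least $3$, and let $\Gamma<\aut(\TT_1)\times\aut(\TT_2)$ be a cocompact lattice. The following are equivalent:
\begin{enumerate}
\item the closure of at least one of the two projections of $\Gamma$ is not locally $\infty$-transitive;
\item $\hb^n(\Gamma)\cong\hb^n(F_2)$ for every $n\geq2$;
\item $\hb^2(\Gamma)$ is infinite dimensional.
\end{enumerate}
\end{cor_intro}

The closest earlier results are two extension theorems. Frigerio, Pozzetti and Sisto \cite{FPS} extend exact bounded classes of any degree $n\geq2$ from hyperbolically embedded subgroups. Kimura \cite[Theorem~1.1]{Kimura} allows the subgroup to act on its orbit with an infinite kernel, provided that the action modulo the kernel is proper and the translates of the orbit are quasiconvex and geometrically separated. Combined with \cite{MZ}, these theorems give infinite dimensionality in all degrees $n\geq 2$ for acylindrically hyperbolic groups and many big mapping class groups.

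Both arguments need distinct translates of the orbit to have bounded coarse intersection. Theorem~\ref{thm:main} has no such assumption. In Section~\ref{sec:examples} we exhibit an action on a tree to which it applies and for which no unbounded orbit satisfies Kimura's conditions. We also deduce that $\mathrm{Diff}_0(\Sigma)$ and $\mathrm{Homeo}_0(\Sigma)$, for $\Sigma$ a closed orientable surface of genus at least two, have infinite dimensional bounded cohomology in every degree $n\geq2$. Degree two is due to Bowden, Hensel and Webb \cite{BHW}.

\section{Notation}\label{sec:notation}

Until the end of Section~\ref{sec:main} we work in the setting of Theorem~\ref{thm:main}. The Gromov product is $(x|y)_p$, and $\delta_X$ is such that
\[
(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta_X\qquad\text{for all }x,y,z,p\in X.
\]

Given an ordered pair $(x,y)$, the \emph{height} and the \emph{position} of $z\in X$ are
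\[
h(z):=(x|y)_z,\qquad \pi(z)=\pi_{xy}(z):=(y|z)_x\in[0,d(x,y)].
\]
The function $\pi$ is $1$-Lipschitz, $d(x,z)=h(z)+\pi(z)$, and $d(y,z)=h(z)+d(x,y)-\pi(z)$. Substituting these formulas in the triangle inequality and in the four point condition gives
\[
-h(p)\leq d(z,p)-h(z)-|\pi(z)-\pi(p)|\leq h(p)+2\delta_X.
\]
We record the two consequences that we need:
\begin{gather}
\big|\,d(z,p)-h(z)-|\pi(z)-\pi(p)|\,\big|\leq h(p)+2\delta_X,\label{eq:tree}\\
(x|z)_p\geq\pi(p)-\pi(z),\qquad (y|z)_p\geq\pi(z)-\pi(p).\label{eq:product}
\end{gather}

Let $\rho_p(x,y)$ be the infimum of $\sum_ie^{-\kappa(x_{i-1}|x_i)_p}$ over all sequences $x=x_0,\dots,x_k=y$ with $k\geq1$. This function is symmetric, satisfies the triangle inequality, and is invariant under isometries acting on $p,x,y$. We fix $\kappa>0$ so small that
\begin{equation}\label{eq:visual}
\tfrac12e^{-\kappa(x|y)_p}\leq\rho_p(x,y)\leq e^{-\kappa(x|y)_p}
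\end{equation}
for all $p,x,y$; see \cite[Proposition~5.16]{Vaisala}.

For a group $G$, let $C_n(G)$ be the real vector space with basis the $G$-orbits in $G^{n+1}$, which we call simplices, with the $\ell^1$-norm. The orbit of $(1,g_1,g_1g_2,\dots,g_1\cdots g_n)$ is written $[g_1|\cdots|g_n]$. The dual of the complex $C_\bullet(G)$ is $\cb^\bullet(G)$. Finally, $\NN=\{1,2,\dots\}$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The strategy}
As in \cite{IPS}, we read a word along each geodesic. Its letters record the translates of certain paths, called markers, that the geodesic passes. We then want to turn the words on the edges of a simplex of $X$ into a chain of bounded norm in a free group.

There are two difficulties. The first is that ``passing a marker'' is a coarse notion, so two geodesics that travel together need not read the same word. We give each marker a weight and read it when the weight exceeds a random threshold. The weights for two such geodesics differ by an amount that decays exponentially with the distance from the points where they branch. Hence the number $R$ of doubtful letters in a simplex has bounded moments.

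The second difficulty is that the words are arbitrarily long. We show that they are products of a number of blocks that is linear in $R$. The required chains can then be built by induction, as in the acyclic carrier theorem, inside the free group on the blocks, at a cost polynomial in $R$.

\subsection{Choice of words}
By \cite[Proposition~2]{BF} there are loxodromic elements $a,b,c,u\in\Gamma$ such that the eight elements of $U:=\{a^{\pm1},b^{\pm1},c^{\pm1},u^{\pm1}\}$ are pairwise inequivalent. (The proposition is stated for graphs, and $X$ is equivariantly quasi-isometric to a graph.) In particular, their attracting fixed points are distinct.

Let $N$ be a large integer. A \emph{long word} is a non-empty word $v_1^{k_1}\cdots v_s^{k_s}$ with $v_i\in U$, $v_{i+1}\neq v_i^{\pm1}$ and $k_i\geq N$. Together with $g\in\Gamma$ it determines a \emph{long path}, whose vertices are the points $gwo$ with $w$ a prefix of the word. The part corresponding to $v_i^{k_i}$ is a \emph{run of type $v_i$}.

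Two consecutive runs form a quasi-geodesic with constants independent of $N$. By the local-to-global principle and the Morse lemma \cite[Chapter~3]{CDP}, for large $N$ all long paths are uniform quasi-geodesics, and there is $K_0$ independent of $N$ such that
\begin{equation}\label{eq:morse}
(p|q)_z\leq K_0\quad\text{whenever $p,z,q$ lie in this order on a long path.}
\end{equation}
Put $\tau:=e^{-\kappa K_0}/5$ and $K:=\kappa^{-1}\log(1/\tau)$.

We write $O(1)$ for a quantity bounded in terms of $X,o,U,K_0$ and $\kappa$ only, and so independently of $N$. The number $\Lambda:=\min\{d(o,v^ko):v\in U,\ k\geq N\}$ tends to infinity with $N$. We fix $N$ so that $\Lambda$ is much larger than the finitely many $O(1)$ bounds that occur below.

For $j\in\NN$ define
\[
\alpha_j:=a^Nb^{Nj}c^N,\qquad \beta_j:=u^{Nj}\alpha_ju^{-Nj}.
\]
A non-empty reduced word in the $\beta_j$ becomes a long word once adjacent powers of $u$ are merged. So the $\beta_j$ freely generate a subgroup $\FF<\Gamma$, and the orbit map is injective on $\FF$.

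\begin{defi}
A long path from $p^-$ to $p^+$ \emph{follows} $(x,y)$ if $(x|p^+)_{p^-}\leq K$ and $(y|p^-)_{p^+}\leq K$. The \emph{shadow} of a subpath from $p$ to $q$ is then the interval $[\pi(p),\pi(q)]$.
\end{defi}

\begin{lemma}\label{lem:follow}
If a long path follows $(x,y)$, then its vertices have height $O(1)$, and $\pi(q)-\pi(p)=d(p,q)+O(1)$ whenever $p$ precedes $q$.
\end{lemma}

\begin{proof}
We have $(y|p^+)_{p^-}\geq d(p^-,p^+)-K>K+\delta_X$. Since $(x|p^+)_{p^-}\leq K$, hyperbolicity gives $h(p^-)\leq K+\delta_X$. The same bound holds for $h(p^+)$. From $d(x,p^+)-d(x,p^-)=d(p^-,p^+)+O(1)$ we get $\pi(p^+)-\pi(p^-)=d(p^-,p^+)+O(1)$.

For any vertex $p$, \eqref{eq:morse} and \eqref{eq:tree} now give
\[
K_0\geq(p^-|p^+)_p=h(p)+\operatorname{dist}\big(\pi(p),[\pi(p^-),\pi(p^+)]\big)+O(1).
\]
Hence $h(p)=O(1)$ and $\pi(p)=\pi(p^-)+d(p^-,p)+O(1)$. Finally, \eqref{eq:morse} gives $d(p^-,q)=d(p^-,p)+d(p,q)+O(1)$.
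\end{proof}

\begin{lemma}\label{lem:runs}
There is $D_0=O(1)$ such that two runs of different types, lying on long paths that follow the same pair, have shadows overlapping in length at most $D_0$.
\end{lemma}

\begin{proof}
Let the types be $v\neq v'$, and suppose that the overlap $[s,s']$ is long. Consecutive vertices are at distance $O(1)$. So the first run has vertices $go$ and $gv^io$, and the second has vertices $g'o$ and $g'v'^jo$, with positions $s+O(1)$ and $s'+O(1)$ respectively. By Lemma~\ref{lem:follow} the exponents $i,j$ are positive, and they grow at least linearly in $s'-s$. By \eqref{eq:tree}, the element $\gamma=g'^{-1}g$ satisfies $d(\gamma o,o)=O(1)$ and $d(\gamma v^io,v'^jo)=O(1)$. As $v\not\sim v'$, this bounds $s'-s$.
\end{proof}

\begin{defi}
A \emph{marker} is a triple $m=(g,j,\pm)\in\Gamma\times\NN\times\{+,-\}$, viewed as the long path of $\alpha_j^{\pm1}$ starting at $go$. We write $m^-,m^+$ for its initial and final points and $|m|:=d(m^-,m^+)$. Its \emph{label} is $\beta_j^{\pm1}$ and its \emph{reverse} is $(g\alpha_j^{\pm1},j,\mp)$. Its \emph{weight} for the pair $(x,y)$ is
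\[
\lambda_{xy}(m):=\min\{\rho_{m^-}(x,m^+),\ \rho_{m^+}(y,m^-)\}\leq1.
\]
Let $M(x,y)$ be the set of markers with $\lambda_{xy}(m)>\tau$.
\end{defi}

By \eqref{eq:visual}, every marker in $M(x,y)$ follows $(x,y)$.

\begin{lemma}\label{lem:rigid}
There is $D=O(1)$, $D\geq1$, with the following property. If the shadows of $m,m'\in M(x,y)$ overlap in length more than $D$, then $m$ and $m'$ have the same label, $d(m^-,m'^-)\leq D$ and $d(m^+,m'^+)\leq D$.
\end{lemma}

\begin{proof}
Let $s_0<s_1<s_2<s_3$ and $s'_0<s'_1<s'_2<s'_3$ be the positions of the endpoints of the runs of $m$ and $m'$. Suppose that the overlap exceeds $9D_0$. Then some run of $m$ and some run of $m'$ overlap by more than $D_0$, so they have the same type. Thus $m$ and $m'$ have the same sign, and their $k$-th runs have intersecting shadows for some $k$.

If the $k$-th runs have intersecting shadows and $k<3$, then $|s_k-s'_k|\leq D_0$. Otherwise the $k$-th run of one marker would overlap the next run of the other by more than $D_0$. Similarly, $|s_{k-1}-s'_{k-1}|\leq D_0$ if $k>1$. In all cases the middle runs have intersecting shadows, and therefore $|s_1-s_1'|,|s_2-s_2'|\leq D_0$.

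Let $j,j'$ be the indices of the two markers. By Lemma~\ref{lem:follow}, the numbers $d(o,b^{Nj}o)$ and $d(o,b^{Nj'}o)$ differ by $O(1)$. If $j\neq j'$, they differ by at least $\Lambda-2K_0$ by \eqref{eq:morse}. So $j=j'$. Corresponding outer runs have equal lengths, hence $|s_0-s_0'|$ and $|s_3-s_3'|$ are $O(1)$, and \eqref{eq:tree} concludes the proof.
\end{proof}

Shadows of markers are longer than $100D$. So overlapping by more than $D$ is an equivalence relation on $M(x,y)$. We call its classes the \emph{clusters} of $(x,y)$. They are finite in number and linearly ordered by position. A cluster $C$ has a label, a shadow (the union of the shadows of its markers), and a weight $\lambda(C):=\sup_{m\in C}\lambda_{xy}(m)$.

If the cluster of $m$ precedes that of $m'$, then $\pi(m'^-)\geq\pi(m^+)-D$, and \eqref{eq:tree} gives $d(m^-,m'^+)-d(m^+,m'^-)\geq|m|+|m'|-O(1)$. Thus, for markers in different clusters,
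\begin{equation}\label{eq:order}
m\text{ precedes }m'\iff d(m^+,m'^-)<d(m^-,m'^+).
\end{equation}
The right-hand side does not involve $(x,y)$.

\subsection{Labellings}
Fix a subset $J\subseteq\NN$ and a threshold $t\in[\tau,2\tau]$. A marker or a cluster is \emph{active} for $(x,y)$ if its label is $\beta_j^{\pm1}$ with $j\in J$ and its weight exceeds $t$.

Let $S\subset X$ be finite. Consider the active clusters of all the pairs $(x,y)\in S^2$, those of different pairs being regarded as different objects. Declare two of them related if they contain a common marker that is active for both pairs. The classes of the equivalence relation so generated are the \emph{walls} of $S$. Each wall has a label. Reversal inverts labels, so it is an involution without fixed points on the set of walls.

Let $G_S$ be the free group generated by the walls, the reverse of $\omega$ being $\omega^{-1}$. Labels define a homomorphism $\nu\colon G_S\to\FF$. For $x,y\in S$, let $w_{xy}$ be the word that lists in order the walls of the active clusters of $(x,y)$. Then $w_{xx}$ is empty and $w_{yx}=w_{xy}^{-1}$. An inclusion $S'\subseteq S$ induces a homomorphism $G_{S'}\to G_S$ that sends walls to walls and preserves labels and the words $w_{xy}$. These homomorphisms are compatible with composition of inclusions.

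\begin{defi}
For a cluster $C$ of $(x,y)\in S^2$, let $r_S(C)$ be the distance from its shadow to $\pi_{xy}(S)$. An active cluster is \emph{stable} if
\[
\lambda(C)>t+e^{-\kappa r_S(C)},
\]
and \emph{unstable} otherwise. Let $R(S)=R^{J,t}(S)$ be the total number of unstable clusters. A wall is \emph{regular} if all its clusters are stable, and \emph{singular} otherwise.
\end{defi}

Stability is preserved by reversal. If $S'\subseteq S$, a cluster of a pair in $S'$ that is stable for $S$ is stable for $S'$. In particular $R(S')\leq R(S)$. We write $\mathbb E$ for the average over $t\in[\tau,2\tau]$.

\begin{lemma}\label{lem:moments}
For every $k\geq1$, $\mathbb E\big[R^{\NN,t}(S)^k\big]$ is bounded in terms of $k$ and $|S|$, uniformly in $S$.
\end{lemma}

\begin{proof}
A cluster $C$ is active and unstable only if $\lambda(C)-e^{-\kappa r_S(C)}\leq t<\lambda(C)$. This has probability at most $e^{-\kappa r_S(C)}/\tau$. For a given pair, a point lies in the shadows of at most two clusters. Moreover, the left endpoints of these shadows are more than $1$ apart, and so are the right endpoints. Hence, for each integer $i\geq0$, at most $4|S|^3$ clusters in total satisfy $i\leq r_S(C)<i+1$. By Minkowski's inequality,
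\[
\mathbb E\big[R^{\NN,t}(S)^k\big]^{1/k}\leq4|S|^3\,\tau^{-1/k}\sum_{i\geq0}e^{-\kappa i/k}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:wall}
Suppose that the wall $\omega$ contains a stable cluster $C$ of $(x,y)$. Let $S^-(\omega)$ and $S^+(\omega)$ be the sets of $z\in S$ with $\pi_{xy}(z)$ to the left and to the right of the shadow of $C$. Then $S=S^-(\omega)\sqcup S^+(\omega)$. There is a marker $m_\omega$ that is active for all pairs in $S^-(\omega)\times S^+(\omega)$, and $\omega$ consists exactly of the clusters of $m_\omega$ for these pairs.
\end{lemma}

\begin{proof}
Write $r=r_S(C)$ and $S^\pm=S^\pm(\omega)$. Since $\lambda(C)\leq1$, stability forces $r>0$, so $S=S^-\sqcup S^+$. Choose $m=m_\omega\in C$ with $\lambda_{xy}(m)>t+e^{-\kappa r}$. If $x'\in S^-$, then $(x|x')_{m^-}\geq r$ by \eqref{eq:product}, and therefore
\[
\rho_{m^-}(x',m^+)\geq\rho_{m^-}(x,m^+)-\rho_{m^-}(x,x')>t.
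\]
In the same way $\rho_{m^+}(y',m^-)>t$ for $y'\in S^+$. Thus $m$ is active for all pairs in $S^-\times S^+$, and the corresponding clusters belong to $\omega$.

It remains to see that this family of clusters is closed under the generating relation. Let $m'$ belong to one of them and be active for some $(x'',y'')\in S^2$. The endpoints of $m'$ are within $D$ of those of $m$, and $m'$ follows $(x'',y'')$. So
\[
d(x'',m^+)-d(x'',m^-)\geq|m|-O(1)>0.
\]
For $z\in S^+$, on the other hand, \eqref{eq:tree} gives $d(z,m^+)-d(z,m^-)=-|m|+O(1)<0$. Hence $x''\in S^-$, and similarly $y''\in S^+$. Now $m$ and $m'$ both lie in $M(x'',y'')$ and their endpoints are $D$-close, so they are in the same cluster of $(x'',y'')$.
\end{proof}

In particular, the partition depends only on $\omega$. Regular walls have the following properties.
\begin{enumerate}[(W1)]
\item A regular wall $\omega$ occurs once in $w_{xy}$ if $(x,y)\in S^-(\omega)\times S^+(\omega)$, and does not occur otherwise. Also $S^\pm(\omega^{-1})=S^\mp(\omega)$.
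\item Along any word $w_{xy}$, the sets $S^-(\omega)$ of the regular letters are non-decreasing.
\item If two regular walls both occur in two words, they occur in the same order.
\item If $S'\subseteq S$, a regular wall of $S$ is the image of at most one wall of $S'$, and that wall is regular.
\end{enumerate}
Indeed, (W1) is part of the lemma, and (W2) follows by applying the lemma to the clusters of $(x,y)$. Property (W3) is \eqref{eq:order} for the markers $m_\omega$. Property (W4) holds because $m_\omega$ is active in every cluster of $\omega$.

\begin{defi}
The set $S$ is \emph{flat} if $w_{xy}w_{yz}=w_{xz}$ in $G_{\{x,y,z\}}$ for all $x,y,z\in S$.
\end{defi}

Let $p_J\colon\FF\to\FF$ be the homomorphism that fixes $\beta_j$ for $j\in J$ and kills the other generators.

\begin{lemma}\label{lem:flat}
The set $S$ is flat if $R(S)=0$ or if $S\subset\FF o$. Moreover, $\nu(w_{go,g'o})=p_J(g^{-1}g')$ for all $g,g'\in\FF$.
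\end{lemma}

\begin{proof}
We may assume that $S=\{x,y,z\}$ has three elements when proving flatness. If $R(S)=0$, all walls are regular. Let $w_x$ be the product of the walls with $S^-(\omega)=\{x\}$, in the order in which they occur in both $w_{xy}$ and $w_{xz}$. Define $w_y,w_z$ similarly. By (W1) and (W2) we have $w_{xy}=w_xw_y^{-1}$, and likewise for the other pairs. So $S$ is flat.

Next, attach to the edge $(g,g\beta_j)$ of the Cayley tree of $\FF$ the marker $(gu^{Nj},j,+)$, and to the opposite edge its reverse. Let $x=go$ and $y=g'o$ with $g\neq g'$ in $\FF$. The long path from $x$ to $y$ given by $g^{-1}g'$ follows $(x,y)$. It consists of the markers of the edges of the geodesic $[g,g']$ and of runs of type $u^{\pm1}$. By \eqref{eq:morse} and \eqref{eq:visual}, these markers have weight greater than $2\tau$. By Lemma~\ref{lem:follow} they lie in distinct clusters, in the order of the edges.

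There are no other clusters. Indeed, the shadows of the runs of the path divide $[0,d(x,y)]$ into intervals of length at least $\Lambda-O(1)$. So the first run of any $m\in M(x,y)$ overlaps one of them by at least $\Lambda/2-O(1)$. By Lemma~\ref{lem:runs} that run is not of type $u^{\pm1}$, so $m$ is in the cluster of the marker of an edge.

Hence $w_{xy}$ lists the walls of the markers of those edges of $[g,g']$ whose index is in $J$. The wall of such a marker does not depend on the pair for which it is read. Both remaining assertions follow.
\end{proof}

\subsection{Preparatory lemmas}
We say that a wall $\omega$ is \emph{glued} to $\omega'$ if both are regular and, in all the words $w_{xy}$ with $x,y\in S$, every occurrence of $\omega$ is immediately followed by $\omega'$ and every occurrence of $\omega'$ is immediately preceded by $\omega$. Cut each word between any two consecutive letters that are not glued. The pieces are the \emph{blocks} of $S$.

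Each wall lies in a unique block, the inverse of a block is a block, and singular walls are blocks. By (W1), no wall appears twice in a block, with either sign. So the blocks, taken up to inversion, involve disjoint sets of generators. They freely generate a subgroup $B_S<G_S$, and $H_1(B_S,\mathbb R)\to H_1(G_S,\mathbb R)$ is injective.

\begin{lemma}\label{lem:blocks}
Put $A(S):=3|S|^2(1+R(S))$.
\begin{enumerate}
\item The singular walls have at most $|S|^2R(S)$ occurrences in all the words $w_{xy}$ together.
\item Each $w_{xy}$ is a product of at most $A(S)$ blocks.
\item If $S'\subseteq S$, the map $G_{S'}\to G_S$ sends each block of $S'$ to a product of at most $A(S)$ blocks of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A singular wall contains an unstable cluster. If it also contains a stable one, it has at most $|S|^2$ clusters by Lemma~\ref{lem:wall}. Otherwise all its clusters are unstable.

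(2) Let $R'\leq|S|^2R(S)$ be the number of occurrences in (1). We count the cuts $\omega\,|\,\omega'$ in $w_{xy}$. At most $2R'$ of them are adjacent to a singular letter. By (W2), fewer than $|S|$ separate regular letters with different partitions.

For any other cut, $\omega$ and $\omega'$ are regular with the same partition. They occur in the same words and in the same order. As they are not glued, some letter lies between them in some word $w_{x'y'}$. If that letter were regular, it would have the same partition by (W2). It would then lie between $\omega$ and $\omega'$ in $w_{xy}$ by (W1) and (W3), which is impossible. So it is singular. By (W3), different cuts give different occurrences of singular letters in this way. Hence there are fewer than $3R'+|S|$ cuts in all.

(3) Let $x,y\in S'$. Suppose that two consecutive letters of $w_{xy}$, read as walls of $S'$, have images that are glued in $S$. By (W4) the two letters are regular and are the only preimages of their images. So they are glued in $S'$. Thus every cut for $S'$ is a cut for $S$, and (2) applies.
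\end{proof}

Let $G$ be a free group with a given basis. Define $\Pi\colon C_1(G)\to C_1(G)$ by
\[
\Pi[s_1\cdots s_k]:=\tfrac12\sum_{i=1}^k\big([s_i]-[s_i^{-1}]\big),
\]
where the $s_i$ are basis elements or their inverses. Then $\Pi^2=\Pi$, and $\Pi z=0$ if and only if $z$ is null-homologous. Diameters of simplices are measured in the word metric.

\begin{lemma}\label{lem:fill}
There are linear maps $\Theta\colon C_n(G)\to C_{n+1}(G)$, $n\geq1$, such that $\partial\Theta z=z$ whenever $z$ is a cycle of degree at least $2$ or a null-homologous $1$-chain. If $z$ is supported on simplices of diameter at most $\Delta$, then so is $\Theta z$, and $\|\Theta z\|\leq c_n(1+\Delta)\|z\|$ with $c_n$ depending only on $n$. The maps $\Theta$ commute with isomorphisms that preserve the basis up to inversion.
\end{lemma}

\begin{proof}
We work with chains on $G^{n+1}$ before passing to orbits. Let $\Pi$ be the identity in degree $0$ and zero in degrees at least $2$. In degree $1$, let $\Pi(g,g')$ be the sum of $\frac12((e^-,e^+)-(e^+,e^-))$ over the oriented edges $e$ of the geodesic $[g,g']$ in the Cayley tree. This is an equivariant chain map that induces the map defined above.

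Put $\Theta=0$ in degree $0$. Inductively, let $\Theta\sigma$ be the cone from the first vertex of $\sigma$ over the cycle $\sigma-\Pi\sigma-\Theta\partial\sigma$. Then $\partial\Theta+\Theta\partial=\mathrm{id}-\Pi$, and all vertices of $\Theta\sigma$ lie in the convex hull of $\sigma$. In degree $1$ we have $\|\Theta\sigma\|\leq1+\operatorname{diam}\sigma$. In higher degrees $\|\Theta\sigma\|\leq1+\|\Theta\partial\sigma\|$. The lemma follows.
\end{proof}

\subsection{The chain map}
For $\sigma=(x_0,\dots,x_n)\in X^{n+1}$ let $S=S(\sigma)$ be the set of its entries, and write $w_{ij}=w_{x_ix_j}$. Chains associated with faces of $\sigma$ are pushed forward to $G_S$ without further mention. Let $\Pi_S$ be the map $\Pi$ for $G_S$ and its basis of walls; it commutes with these pushforwards. For $n=1$ and $n=2$ respectively, set
\[
\Phi(\sigma):=[w_{01}]-\Pi_S[w_{01}],\qquad
\eta(\sigma):=\Pi_S\big([w_{12}]-[w_{02}]+[w_{01}]\big).
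\]
For $n\geq2$ define inductively
\[
\Phi(\sigma):=\begin{cases}
[w_{01}|w_{12}|\cdots|w_{n-1,n}]&\text{if $S$ is flat,}\\
\Theta\,\Phi(\partial\sigma)&\text{otherwise,}
\end{cases}
\]
where $\Theta$ refers to the group $B_S$ and its basis of blocks.

\begin{prop}\label{prop:chain}
For $n\geq2$, the chain $\Phi(\sigma)$ is well defined, lies in $C_n(B_S)$, and satisfies $\partial\Phi(\sigma)=\Phi(\partial\sigma)$. Its norm, and the diameters in $B_S$ of its simplices, are at most $(2+R(S))^{k_n}$, where $k_n$ depends only on $n$. Moreover $\|\eta(\sigma)\|\leq27R(S)$ for $n=2$.
\end{prop}

\begin{proof}
Let $n=2$. By (W1), the exponent sum of a regular wall $\omega$ in $w_{xy}$ is $\mathbf 1_{S^+(\omega)}(y)-\mathbf 1_{S^+(\omega)}(x)$. So regular walls cancel in $\eta(\sigma)$. Thus $\eta(\sigma)$ is a combination of singular walls, and $\|\eta(\sigma)\|\leq3|S|^2R(S)\leq 27R(S)$ by Lemma~\ref{lem:blocks}(1). It follows that
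\[
\Phi(\partial\sigma)=[w_{12}]-[w_{02}]+[w_{01}]-\eta(\sigma)
\]
lies in $C_1(B_S)$ and is supported on simplices of diameter at most $A(S)$. It is killed by $\Pi_S$, so it is null-homologous in $G_S$, and hence in $B_S$. If $S$ is not flat, Lemma~\ref{lem:fill} gives the assertions. If $S$ is flat, then $\eta(\sigma)=0$ and $\partial[w_{01}|w_{12}]=\Phi(\partial\sigma)$.

Let $n\geq3$. By induction and Lemma~\ref{lem:blocks}(3), the chain $\Phi(\partial\sigma)$ lies in $C_{n-1}(B_S)$. It is a cycle, because its boundary is $\Phi(\partial\partial\sigma)=0$. Its norm is at most $(n+1)(2+R(S))^{k_{n-1}}$, and its simplices have diameter at most $A(S)(2+R(S))^{k_{n-1}}$. If $S$ is not flat we apply Lemma~\ref{lem:fill} again. If $S$ is flat, then so are the vertex sets of the faces, and the boundary formula is immediate.

In the flat case, for every $n\geq2$, $\Phi(\sigma)$ is one simplex of diameter at most $A(S)$.
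\end{proof}

\subsection{Conclusion of the proof}
We first remove the correction term in degree one, using the summable chains of Mitsumatsu \cite{Mitsumatsu}. For $s=\beta_j^{\pm1}$ put
\[
\mu[s]:=\sum_{k\geq0}2^{-k-1}\big[s^{2^k}\big|s^{2^k}\big].
\]
This lies in the $\ell^1$-completion of $C_2(\FF)$, has norm $1$, and satisfies $\partial\mu[s]=[s]$. Extend $\mu$ linearly. Let $\Psi=\Psi^{J,t}$ send each point of $X$ to the unique $0$-simplex of $\FF$, and set
\[
\Psi(\sigma):=\begin{cases}
[\nu(w_{01})]&n=1,\\
\nu\Phi(\sigma)+\mu\nu\eta(\sigma)&n=2,\\
\nu\Phi(\sigma)&n\geq3.
\end{cases}
\]
This is a chain map. In degree $2$ we have $\partial\Psi(\sigma)=\nu\Phi(\partial\sigma)+\nu\eta(\sigma)=\Psi(\partial\sigma)$. In degree $3$ we use $\nu\eta(\partial\sigma)=0$, which follows from $\partial\partial=0$. In higher degrees we use Proposition~\ref{prop:chain}.

An element $\gamma\in\Gamma$ induces an isomorphism $G_S\to G_{\gamma S}$ that preserves walls, blocks, labels and words. Hence $\Psi(\gamma\sigma)=\Psi(\sigma)$.

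For fixed $\sigma$ there are finitely many clusters. Being active, being stable, and sharing an active marker are conditions that each hold for $t$ in an interval. So $\Psi^{J,t}(\sigma)$ is a step function of $t$.

If $S$ is flat, $\Psi(\sigma)$ is a single simplex. By Lemma~\ref{lem:flat} and Proposition~\ref{prop:chain}, there are therefore $C_n,k_n\geq1$, depending only on $n$, such that
\begin{equation}\label{eq:norm}
\|\Psi^{J,t}(\sigma)\|\leq1+C_n\,R^{J,t}(S)^{k_n}.
\end{equation}
Lemma~\ref{lem:flat} also gives
\begin{equation}\label{eq:restr}
\Psi^{J,t}(g_0o,\dots,g_no)=p_J(g_0,\dots,g_n)\qquad\text{for }g_0,\dots,g_n\in\FF.
\end{equation}

Finally we average so as to dilute the error in \eqref{eq:norm}. Fix $L\in\NN$. For $1\leq i\leq L$ let $J_i:=\{j\in\NN:j\equiv i\bmod L\}$. Let $F<\FF$ be the subgroup generated by
\[
\gamma_k:=\beta_{kL+1}\beta_{kL+2}\cdots\beta_{kL+L},\qquad k\geq0.
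\]
It is free on these elements, since $p_{J_1}$ sends them to distinct basis elements. Define $\theta\colon\FF\to F$ by $\theta(\beta_{kL+i})=\gamma_k$ for $1\leq i\leq L$. Then $\theta\circ p_{J_i}$ is the identity on $F$ for each $i$. For $f\in\cb^n(F)$ put
\[
(Ef)(\sigma):=\frac1L\sum_{i=1}^L\mathbb E\big[\langle f,\theta\Psi^{J_i,t}(\sigma)\rangle\big].
\]
Then $Ef$ is $\Gamma$-invariant, $E$ commutes with the differentials, and $\res Ef=f$ by \eqref{eq:restr}.

Whether an active cluster is stable does not depend on $J$, so $\sum_iR^{J_i,t}(S)=R^{\NN,t}(S)$. By \eqref{eq:norm},
\[
|(Ef)(\sigma)|\leq\Big(1+\frac{C_n}{L}\,\mathbb E\big[R^{\NN,t}(S)^{k_n}\big]\Big)\|f\|_\infty.
\]
By Lemma~\ref{lem:moments}, the expectation is bounded independently of $\sigma$ and $L$. So $E$ is bounded in every degree, and for large $L$ its norm is at most $1+\varepsilon$ in degrees $n\leq n_0$. The last assertion of Theorem~\ref{thm:main} follows from \cite[Theorem~B]{MZ}.\qed

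\section{Local $\infty$-transitivity and bounded cohomology}\label{sec:trees}

In this section $\Gamma$ and $\TT$ are as in Theorem~\ref{thm:trees}, and segments are oriented geodesics between vertices.

\begin{lemma}\label{lem:BFtree}
If neither $(i)$ nor $(ii)$ holds, then $\Gamma$ contains two independent loxodromic elements that are not equivalent.
\end{lemma}

\begin{proof}
The action is minimal and fixes no end, and $\TT$ is neither bounded nor a line. So there are infinitely many pairwise independent loxodromic elements, and every segment lies on an axis \cite[Lemma~4.3]{Paulin}. If $g\not\sim g'$, we conjugate $g'$ by a high power of an element independent of both, and obtain the required pair. It thus suffices to show that $(i)$ holds if all loxodromic elements are equivalent.

Fix a loxodromic $g$ with translation length $l$. Any segment $s$ lies, positively oriented, on the axis of some $g'$. As $g'\sim g$, arbitrarily long pieces of that axis have translates on the axis of $g$, with the same orientation. Long pieces contain $\langle g'\rangle$-translates of $s$. Hence, for each $n$, there are at most $l$ orbits of segments of length $n$.

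Deleting the last edge maps the orbits of length $n+1$ onto the orbits of length $n$. So this map is bijective for all $n\geq n_1$, say. Consequently, two segments of equal length that share their first $n_1$ edges are in the same orbit.

Now let $d(x,y)=d(x,y')$. As $x$ has valence at least $3$, there is a vertex $z$ at distance $n_1$ from $x$ such that $[z,y]$ and $[z,y']$ both pass through $x$. An element sending the first segment to the second fixes $x$ and sends $y$ to $y'$.
\end{proof}

The proof of the next lemma in case $(i)$ follows the method of aligned chains of \cite{BuMo}. We include it because $\TT$ need not be locally finite.

\begin{lemma}\label{lem:vanish}
In cases $(i)$ and $(ii)$, $\hb^n(\Gamma\acts\VV)=0$ for all $n\geq1$.
\end{lemma}

\begin{proof}
If a group preserves a mean on a set, integration in the first variable contracts the complex of bounded invariant cochains in positive degrees. In case $(ii)$, a Banach limit along a ray to the fixed end is such a mean on $\VV$, because any two of these rays eventually agree up to a shift.

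In case $(i)$ we use alternating chains and cochains, which give the same cohomology. Call a finite set of vertices \emph{aligned} if it lies on a geodesic. For finite $S\subset\VV$, let $\hat S$ consist of the medians of all triples in $S$. It contains $S$, has at most $2|S|$ points, and is the vertex set of a finite tree obtained from the convex hull of $S$ by merging edges. The simplicial complex $Y_S$ of aligned subsets of $\hat S$ is contractible. Indeed, the link of a leaf is a cone on its neighbour, so leaves can be removed one at a time. Also $Y_{S'}\subseteq Y_S$ for $S'\subseteq S$.

Let $\phi$ be the identity on vertices. For a simplex $\sigma$ with vertex set $S$, let $\phi(\sigma)$ be the filling of $\phi(\partial\sigma)$ in $Y_S$ of least Euclidean norm. Only finitely many combinatorial configurations occur in each degree. So $\phi$ is a bounded equivariant chain map into the aligned chains. The same procedure in the full simplex on $\hat S$ gives a bounded equivariant homotopy between $\phi$ and the identity. Thus the identity of $\hb^n(\Gamma\acts\VV)$ factors through the cohomology of the bounded invariant alternating cochains on aligned tuples.

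By $(i)$, vertices at even distance lie in the same orbit, and two segments of equal length are in the same orbit exactly when their initial vertices are. Identify a line in $\TT$ with $\ZZ$, and let $W$ be the group of isometries of $\ZZ$ that preserve the $\Gamma$-orbit of each vertex. The $\Gamma$-orbits of aligned tuples then correspond to the $W$-orbits of tuples in $\ZZ$. Since $W$ is amenable, it preserves a mean on $\ZZ$, and the cohomology vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
If $(i)$ and $(ii)$ fail, then $(iii)$ holds by Lemma~\ref{lem:BFtree} and Theorem~\ref{thm:main}: choose $o\in\VV$ and restrict cochains to $\VV$. In case $(iii)$, the assertion on dimensions follows from \cite[Theorem~B]{MZ}. By Lemma~\ref{lem:vanish}, $(iii)$ therefore excludes $(i)$ and $(ii)$. Finally, in case $(i)$ a vertex stabiliser fixes no end, so $(ii)$ fails.
\end{proof}

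\section{The isomorphism type}\label{sec:iso}

We prove Theorem~\ref{thm:iso} by Pe{\l}czy\'nski's decomposition method \cite{Pel}. Fix $n\geq2$ and a free group $F$ of countably infinite rank. For seminormed spaces, write $Y\preceq Z$ if there are bounded linear maps $Y\to Z\to Y$ whose composition is the identity. In that case $Z\cong Y\oplus Y'$, where $Y'$ is the kernel of the second map.

For a group $G$ let $W(G):=\hb^n(G,\ell^\infty(\NN))$, with trivial action on the coefficients. Its cochains are uniformly bounded sequences of real cochains. Splitting $\NN$ into two subsets gives
\begin{equation}\label{eq:absorb}
W(G)\cong W(G)\oplus W(G)\qquad\text{and}\qquad W(G)\cong\hb^n(G)\oplus W(G).
\end{equation}
Monod and Zhou \cite[Theorem~3.1]{MZ} prove that, for any epimorphism $G\to Q$ and any dual Banach $Q$-module, inflation in bounded cohomology has a left inverse of norm at most one. Hence
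\begin{equation}\label{eq:deflation}
W(\Gamma)\preceq W(F)\qquad\text{for every countable group }\Gamma.
\end{equation}

The next lemma uses the barycentre construction for free products, as in \cite{BBFIPP}.

\begin{lemma}\label{lem:free}
$W(F)\preceq\hb^n(F)$.
\end{lemma}

\begin{proof}
Write $F$ as a free product of subgroups $F^{(k)}$, $k\in\NN$, each identified with $F$. Restriction to the factors gives a bounded map $\hb^n(F)\to W(F)$. We construct a right inverse, using alternating cochains.

Consider the tree whose vertices are the elements of $F$ and the cosets $B=gF^{(k)}$, each coset being joined to its elements. For $x\in F$, let $x^B\in B$ be the neighbour of $B$ in the direction of $x$. Given a bounded sequence of alternating cochains $f_k$ on $F^{(k)}$ of degree $q\geq2$, set
\[
f(x_0,\dots,x_q):=\sum_{B=gF^{(k)}}f_k(g^{-1}x_0^B,\dots,g^{-1}x_q^B).
\]
A term can be non-zero only if $x_0^B,x_1^B,x_2^B$ are distinct, that is, if $B$ is the median of $x_0,x_1,x_2$. So $\|f\|_\infty\leq\sup_k\|f_k\|_\infty$. The cochain $f$ is invariant and restricts to $f_k$ on $F^{(k)}$, and the construction commutes with the differential. This gives the right inverse for $n\geq3$.

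For $n=2$ we first choose canonical representatives. A bounded cocycle $f_k$ on a free group is the coboundary of a quasimorphism, which differs from its homogenisation $\varphi_k$ by at most $\|f_k\|_\infty$. So the sequence $(\delta\varphi_k)$ represents the same class in $W(F)$ as $(f_k)$. It is alternating, has norm at most $4\sup_k\|f_k\|_\infty$, and depends only on that class, linearly. We apply the formula above to this sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Put $Y=\hb^n(\Gamma)$ and $W=W(F)$. By Lemma~\ref{lem:free} and Theorem~\ref{thm:main}, $W\preceq Y$. So \eqref{eq:absorb} gives
\[
Y\cong W\oplus Y'\cong W\oplus W\oplus Y'\cong W\oplus Y.
\]
By \eqref{eq:deflation} and \eqref{eq:absorb},
\[
W\cong W(\Gamma)\oplus W'\cong Y\oplus W(\Gamma)\oplus W'\cong Y\oplus W.
\]
Hence $Y\cong W$. The same argument applies to $F_2$, whose two generators are independent and inequivalent in its Cayley tree.
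\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattices}]
The group $\Gamma$ is finitely presented. It acts on each $\TT_i$ minimally and without fixing an end, by the proof of \cite[Corollary~3]{IPS}. If (1) holds, one of these two actions is not locally $\infty$-transitive. Lemma~\ref{lem:BFtree} and Theorem~\ref{thm:iso} then give (2), which implies (3).

If (1) fails, every quasimorphism on $\Gamma$ is bounded \cite[Corollary~26]{BurgerMonod}. Then $\hb^2(\Gamma)$ embeds in the finite dimensional space $H^2(\Gamma,\mathbb R)$, so (3) fails.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Closed groups of tree automorphisms}
Let $\TT$ be locally finite and let $G<\aut(\TT)$ be closed. Since $G$ acts properly on $\VV$, its continuous bounded cohomology is $\hb^\bullet(G\acts\VV)$ \cite[Chapter~7]{Monod}. Under the hypotheses of Theorem~\ref{thm:trees}, it therefore either vanishes in all positive degrees or is infinite dimensional in all degrees $n\geq2$.

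For example, consider the universal group $\mathrm U(P)$ of Burger and Mozes \cite[Section~3.2]{BurgerMozes}, where $P<\operatorname{Sym}(q)$ and $q\geq3$. It acts minimally on the $q$-regular tree and fixes no end. It is locally $\infty$-transitive exactly when $P$ is $2$-transitive. So the second alternative holds precisely when $P$ is not $2$-transitive. In the same way, Theorem~\ref{thm:trees} extends to all degrees $n\geq2$ the infinite dimensionality proved in degree two by Bargagnati and Bogliolo \cite{BB} for groups with almost prescribed local action.

\subsection{An action without separated orbits}
Let $P$ be the dihedral group acting on the five vertices of a pentagon, and let $G=\mathrm U(P)$. Since $P$ is not $2$-transitive, Theorem~\ref{thm:trees}$(iii)$ holds.

The theorem of \cite{Kimura} requires a subset $Y$ of the tree with quasiconvex, geometrically separated translates, on which $\operatorname{Stab}(Y)/\operatorname{Fix}(Y)$ acts properly and transitively. We show that no unbounded $Y$ has these properties.

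If one did, its stabiliser would contain a loxodromic element. Let $e$ be an edge of its axis and $\xi$ an end of that axis. The pointwise stabiliser $G_e$ is the product of the pointwise stabilisers of the two half-trees determined by $e$. Each of these fixes an unbounded part of $Y$, so it preserves $Y$ by geometric separation. By properness, a finite index subgroup of $G_e$ fixes $Y$ pointwise, and hence fixes $\xi$. However, the stabiliser in $P$ of one point moves all the others. So the pointwise stabiliser of any segment moves each edge prolonging it, and the orbit $G_e\xi$ is infinite. This is a contradiction.

\subsection{Surface homeomorphisms}
Let $\Sigma$ be a closed orientable surface of genus at least two. The fine curve graph has the essential smooth simple closed curves as vertices, with edges joining disjoint curves. Bowden, Hensel and Webb \cite{BHW} prove that it is hyperbolic and that $\mathrm{Diff}_0(\Sigma)$ contains two independent loxodromic elements $g\not\sim g'$. By Theorem~\ref{thm:main}, $\hb^n(\mathrm{Diff}_0(\Sigma))$ is infinite dimensional for every $n\geq2$, the group being taken with the discrete topology. This group is simple, so it has no acylindrically hyperbolic quotient.

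The same conclusion holds for $\mathrm{Homeo}_0(\Sigma)$. It acts on the analogous graph of topological curves. Smooth approximation of curves shows that the smooth graph embeds isometrically in this one, with coarsely dense image. A homeomorphism $\gamma\in\mathrm{Homeo}_0(\Sigma)$ is a uniform limit of elements of $\mathrm{Diff}_0(\Sigma)$, and a close enough approximation changes each of the two vertices $\gamma o$ and $\gamma g^io$ by a distance of at most $2$. Hence $g$ and $g'$ remain inequivalent in $\mathrm{Homeo}_0(\Sigma)$, and Theorem~\ref{thm:main} applies.

\end{document}
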